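\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{reminder}[theorem]{Reminder}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{illustration}[theorem]{Illustration}

\newcommand{\be}{\begin{enumerate}[\upshape (i)]}
\newcommand{\ee}{\end{enumerate}}
\newcommand{\D}{\mathbf D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\hh}{\mathbb H}
\newcommand{\pp}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
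\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\boxtimes}
\newcommand{\la}{\longrightarrow}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Products of stability conditions on $\D^b_{\mathrm{coh}}(X\times Y)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the product problem for Bridgeland stability conditions when one factor is at large volume and the other is arbitrary. Let $\tau$ be one of the stability conditions which Li's construction gives on a projective scheme $Y$, with volume above an explicit bound. For every numerical stability condition $\s$, on every smooth projective variety $X$, we construct a stability condition $\s\bx\tau$ on $X\times Y$. Central charges multiply, phases add, and an exterior product is (semi)stable if and only if both factors are.

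The proof rests on a maximum principle, which shows that bounds on the way a Fourier--Mukai functor moves phases survive base change. It also yields a tensor product theorem for Bridgeland semistable complexes.
\end{abstract}

\subjclass[2020]{Primary 14F08, secondary 18G80}
\keywords{Derived categories, stability conditions, exterior products}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $k$ be an algebraically closed field of any characteristic. For a projective $k$--scheme $Y$ we abbreviate $\D^b_{\mathrm{coh}}(Y)$ to $\D(Y)$, and all functors are derived. The letters $X,X'$ are reserved for smooth projective varieties. Our subject is the notion of stability due to Bridgeland~\cite{Br}, so we start with the definitions.

\begin{reminder}\label{R0.1}
Fix a homomorphism $v:K_0(\D(Y))\la\Lambda$ to a lattice of finite rank. A \emph{pre-stability condition} $\s=(Z,\cP)$ consists of a \emph{central charge} $Z:\Lambda\la\CC$, and of full additive subcategories $\cP(\phi)\subset\D(Y)$ for $\phi\in\RR$, whose nonzero objects are called \emph{semistable of phase $\phi$}. We write $Z(F)$ for $Z(v(F))$. One requires that $Z(F)\in\RR_{>0}e^{i\pi\phi}$ for $0\neq F\in\cP(\phi)$, that $\cP(\phi+1)=\cP(\phi)[1]$, that $\Hom(\cP(\phi),\cP(\phi'))=0$ for $\phi>\phi'$, and that every $F\ne0$ have a finite Harder--Narasimhan (HN) filtration, with semistable factors of phases
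\[
\phi^+(F)=\phi_1>\phi_2>\cdots>\phi_m=\phi^-(F).
\]
The categories $\cP(\phi)$ are abelian and their simple objects are called \emph{stable}. For an interval $I$, the objects with all their phases in $I$ form the subcategory $\cP(I)$.

We call $\s$ a \emph{stability condition} if it has the \emph{support property}: there is a $C>0$ with $|Z(F)|\geq C\|v(F)\|$ for all semistable $F$. These form a complex manifold $\Stab_\Lambda(Y)$. Its topology is defined by the central charges together with the distance
\[
d(\s,\s')=\sup_{F\neq0}\,\max\big\{|\phi^+_\s(F)-\phi^+_{\s'}(F)|,\ |\phi^-_\s(F)-\phi^-_{\s'}(F)|\big\}.
\]
On smooth varieties we always assume that $v$ is \emph{numerical}, meaning that it kills the kernel of the Euler form.
\end{reminder}

Mirror symmetry compares central charges with holomorphic volume forms, and stable objects with special Lagrangians. A product of special Lagrangians is special Lagrangian, and the phases add. This suggests

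\begin{problem}\label{P0.2}
Given stability conditions $\s$ on $X$ and $\tau$ on $Y$, find a stability condition on $X\times Y$, with central charge $Z_\s\otimes Z_\tau$, for which $S\bx F$ is (semi)stable of phase $\phi(S)+\phi(F)$ whenever $S$ and $F$ are (semi)stable.
\end{problem}

For this circle of ideas see Haiden, Katzarkov and Simpson~\cite{HKS} and Fan~\cite{Fan}. On a general $Y$ even the existence of a $\tau$ is a recent theorem, and we need to recall the construction.

\begin{example}\label{E0.3}
Fix an elliptic curve $E$, and let $w$ belong to the upper half plane $\hh$. On $E^n$ put $H=\sum_j\mathrm{pr}_j^*[0]$. By \cite{Liu,LMPSZ} there is a unique stability condition on $E^n$, with respect to the lattice $\Lambda_n=(\ZZ^2)^{\otimes n}$, which has central charge $\int e^{-wH}\mathrm{ch}(-)$ and gives skyscraper sheaves the phase $0$. The double cover $E\la E/{\pm1}=\pp^1$ induces a finite flat map
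\[
q:E^n\la\mathrm{Sym}^n\pp^1=\pp^n .
\]
Let $\iota:Y\la\pp^n$ be a nonempty closed subscheme. Declare $F\in\D(Y)$ to be semistable of phase $\phi$ if $q^*\iota_*F$ is, and give $F$ the class and the central charge of $q^*\iota_*F$. Li~\cite{Li} discovered that, for $\im w$ large, this recipe defines a stability condition $\tau_w$ on $Y$; see \cite{LLL} for the general theory.

We will use the following explicit meaning of ``large''. Take the minimal graded free resolution of the homogeneous coordinate ring of $Y$, let $m_j$ be the largest degree of a generator of its $j^{\rm th}$ term, and put
\[
a(Y)=\frac{2n}{\pi}\,\max_{j\geq1}\frac{m_j}{j},\qquad\qquad a(\pp^n)=0 .
\]
That $\tau_w$ exists for $\im w\geq a(Y)$ is the case $X=\mathrm{Spec}(k)$ of the construction in \S\ref{S3}.
\end{example}

Our first main theorem says that these $\tau_w$ can be multiplied with anything.

\begin{theorem}\label{T0.4}
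Let $Y\subset\pp^n$ be a nonempty closed subscheme, and let $w\in\hh$ satisfy $\im w\geq a(Y)$. For every smooth projective variety $X$, and every $\s\in\Stab_\Lambda(X)$, there is a stability condition
\[
\s\bx\tau_w\in\Stab_{\Lambda\otimes\Lambda_n}(X\times Y)
\]
with central charge $Z_\s\otimes Z_{\tau_w}$, such that for all nonzero $S\in\D(X)$ and $F\in\D(Y)$ we have $v(S\bx F)=v(S)\otimes v(F)$ and
\be
\item $\phi^\pm(S\bx F)=\phi^\pm(S)+\phi^\pm(F)$. In particular $S\bx F$ is semistable if and only if $S$ and $F$ are.
\item $S\bx F$ is stable if and only if $S$ and $F$ are.
\ee
\end{theorem}

\begin{remark}
The bound $a(Y)$ depends on neither $X$ nor $\s$. The stability condition $\s$ need not be geometric, and its central charge need not have discrete image. On the other hand the second factor is not arbitrary: we make no claim about Problem~\ref{P0.2} for a general $\tau\in\Stab(Y)$.
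\end{remark}

\begin{remark}
Problem~\ref{P0.2} has two halves, and the earlier work is mostly about the first, the existence of a stability condition with the right central charge. Liu~\cite{Liu} proved existence when $Y$ is a curve and $Z_\s$ has discrete image. Li, Macr\`i, Perry, Stellari and Zhao~\cite{LMPSZ} proved uniqueness, and a stronger support property, on products of curves of positive genus. Li's construction has been carried over to products of projective spaces by Cheng~\cite{Ch} and by Giovenzana, Robotis, Rota and Zuliani~\cite{GRRZ}.

The second half is the stability of exterior products. The closest result we know is Fan~\cite[Theorem~4.4]{Fan}, which solves Problem~\ref{P0.2} for two elliptic curves. There the exterior products of stable bundles are simple and semihomogeneous, and such bundles are stable for every stability condition. In higher dimension this argument is unavailable, since the stability of $S$ and of $F$ changes across walls. As far as we know the second half was open even for $X=Y=E^2$.
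\end{remark}

One may view $F\mapsto S\bx F$ as the base change to $Y$ of the functor $\D(\mathrm{Spec}(k))\la\D(X)$ taking $k$ to $S$. Our second main theorem is about the base change of any functor.

\begin{defin}\label{D0.7}
Let $T$ be an exact functor between categories with pre-stability conditions $(Z,\cP)$ and $(Z',\cP')$. We say that $T$ has \emph{amplitude in $[b,c]$} if
\[
T\cP(\phi)\subset\cP'\big([\phi+b,\phi+c]\big)\qquad\text{for all }\phi .
\]
The values $b=-\infty$ and $c=\infty$ are allowed. If $T$ has amplitude in $[0,0]$ we say that it \emph{preserves phases}.
\end{defin}

A Fourier--Mukai functor $T:\D(X)\la\D(X')$ has a base change $T_Y:\D(X\times Y)\la\D(X'\times Y)$, defined by pulling back the kernel.

\begin{theorem}\label{T0.8}
The stability conditions constructed in Theorem~\ref{T0.4} have the following property. If a Fourier--Mukai functor $T:\D(X)\la\D(X')$ has amplitude in $[b,c]$ for the stability conditions $\s$ and $\s'$, then $T_Y$ has amplitude in $[b,c]$ for $\s\bx\tau_w$ and $\s'\bx\tau_w$.
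\end{theorem}

\begin{corollary}
The map $\s\mapsto\s\bx\tau_w$ is a holomorphic injection of $\Stab_\Lambda(X)$ into $\Stab_{\Lambda\otimes\Lambda_n}(X\times Y)$, and $d(\s\bx\tau_w,\s'\bx\tau_w)=d(\s,\s')$.
\end{corollary}

\begin{proof}
The inequality $d(\s,\s')\leq c$ means that the identity functor has amplitude in $[-c,c]$, see \cite[Lemma~6.1]{Br}. Hence the distance cannot go up, by Theorem~\ref{T0.8}, and it cannot go down, by Theorem~\ref{T0.4}(i). On central charges the map is linear and injective.
\end{proof}

Here is how the proofs go. Li's method reduces us to $Y=E^n$. The assertion of Theorem~\ref{T0.8} can be iterated, and this reduces us further to $Y=E$, at the price of having to treat every $X$. Now let $w$ vary. A counterexample consists of two semistable objects whose phases are too far apart, and the excess is a bounded harmonic function of $w$. If the counterexample is chosen with minimal discriminant, then it meets no wall for as long as the excess stays positive. By the maximum principle it persists all the way to the real axis. There it can be examined fibre by fibre, and we are back on $X$.

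Induction on a discriminant across walls is a technique we take from Bayer, Macr\`i and Stellari~\cite{BMS}, and the discriminant in question already appears in \cite{Liu}.

The article is arranged as follows. In \S\ref{S1} we list the results we quote. In \S\ref{S2} we state two theorems about products with elliptic curves, and in \S\ref{S3} we deduce Theorems~\ref{T0.4} and~\ref{T0.8} from them. The first of the two is proved in \S\ref{S4} and \S\ref{S5}, and the second in \S\ref{S6}.

\begin{illustration}
Exterior products control ordinary tensor products. A derived tensor product of semistable objects is seldom semistable, but one can say exactly how far its phases may spread, provided that the parameters $w$ are added. The following will be proved at the end of \S\ref{S3}. Two copies of a skyscraper sheaf show that both bounds are sharp.
\end{illustration}

\begin{prop}\label{P0.11}
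Let $w,w'\in\hh$ with $\im w\geq a(Y)$. Suppose that $F\in\D(Y)$ is $\tau_w$--semistable of phase $\phi$, and that $G\in\D(\pp^n)$ is $\tau_{w'}$--semistable of phase $\phi'$. Then the $\tau_{w+w'}$--phases of $F\otimes\iota^*G$ lie in $[\phi+\phi',\phi+\phi'+n]$.
\end{prop}

\begin{remark}
Two questions are left open.
\be
\item Does Theorem~\ref{T0.4} hold for all $\tau$ in a neighbourhood of $\tau_w$?
\item Is $\s\bx\tau_w$ determined by the properties listed in Theorem~\ref{T0.4}? When the second factor is an elliptic curve, uniqueness follows from Lemma~\ref{L1.7}.
\ee
\end{remark}

\section{Background}\label{S1}

Two formal properties of amplitude will be used constantly. A functor has amplitude in $[b,\infty]$ if and only if its right adjoint has amplitude in $[-\infty,-b]$, since the two conditions assert the vanishing of the same Hom groups. And if $T$ has amplitude in $[c,c]$ and kills no nonzero object, then $\phi^\pm(TF)=\phi^\pm(F)+c$ for all $F\neq0$.

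\begin{reminder}\label{R1.1}
Let $\s=(Z,\cP)$ be a stability condition with respect to $\Lambda$. The following may be found in \cite[\S7]{Br}, \cite[Appendix~A]{BMS} and \cite{Ba}.
\be
\item The map $\Stab_\Lambda\la\Hom(\Lambda,\CC)$ is a local homeomorphism, and the categories $\cP(\phi)$ have finite length. For a fixed object, semistability is a closed condition on $\s$ and stability is an open one.
\item The central charges $W$ with $\sup_F|W(F)/Z(F)-1|<\sin(\pi/10)$, where $F$ runs over the semistable objects, lift continuously to stability conditions at distance $\leq1/10$ from $\s$.
\item Let $Q$ be a quadratic form on $\Lambda_\RR$ which is nonnegative on semistable objects, and let $U$ be the set of central charges on whose kernel $Q$ is negative definite. A pre-stability condition admitting such a $Q$, with $Z\in U$, has the support property. The connected component through $\s$ of the preimage of $U$ is then a covering of a component of $U$, and $Q$ remains nonnegative on semistable objects throughout it.
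\item Only finitely many classes of semistable objects have $|Z|$ below a given bound. Hence, given $\phi$ and $M$, there is an $\e>0$ such that every $F\in\cP\big((\phi-\e,\phi+\e)\big)$ with $|Z(F)|\leq M$ lies in $\cP(\phi)$.
\ee
\end{reminder}

\begin{reminder}\label{R1.2}
We also need three tools for comparing and transporting stability conditions.
\be
\item If two pre-stability conditions have the same central charge, and $\cP'(\phi)\subset\cP([\phi-1,\phi+1])$ for all $\phi$, then they are equal. See \cite[\S2.2]{LMPSZ}.
\item Let $T$ be either pushforward along a closed immersion into a smooth variety, or pullback along a finite flat surjection of smooth varieties. Let $T^L$ be its left adjoint. Given a stability condition on the target of $T$, for which $TT^L$ has amplitude in $[0,\infty]$, there is a stability condition on the source, with central charge $Z\circ T$, for which $T$ preserves phases. This is Polishchuk~\cite[Theorem~2.1.2 and the proof of Corollary~2.2.2]{Po}. The support property, with respect to $v\circ T$, is inherited.
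\item A numerical stability condition on a smooth projective variety is invariant under any connected algebraic group acting by Fourier--Mukai autoequivalences, see \cite[\S3.5]{Po}. We only need this for tensoring with $\mathrm{Pic}^0(E)$ on $X\times E$.
\ee
\end{reminder}

\begin{notation}\label{N1.3}
Let $\s=(Z,\cP)\in\Stab_\Lambda(X)$. Let $p:X\times E\la X$ be the projection, and let $j_x:X\la X\times E$ be the fibre over $x\in E(k)$. For $F\in\D(X\times E)$ and $w\in\CC$ put
\[
v(F)=\big(v(j_0^*F),\,v(p_*F)\big)\in\Lambda^2,\qquad R(F)=Z(j_0^*F),\qquad D(F)=Z(p_*F),
\]
\[
Z_w=D-wR,\qquad\qquad Q=\im\big(R\overline D\big).
\]
Thus $Z_w(S\bx V)=Z(S)(\deg V-w\rk V)$. A direct computation gives
\begin{equation}\label{eqQ}
|Z_w|^2-|Z_{\overline w}|^2=4(\im w)\,Q .
\end{equation}
Let $w\in\hh$. A pre-stability condition on $X\times E$ will be called a \emph{$w$--extension} of $\s$ if its central charge is $Z_w$ and all the functors $j_{x*}$ preserve phases. We call $\s$ \emph{rational} if $Z(\Lambda)\subset\QQ+i\QQ$.
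\end{notation}

\begin{reminder}\label{R1.4}
If $\s$ is rational then there is a numerical stability condition on $X\times E$, with central charge $Z_i$, whose heart contains $j_{x*}\cP((0,1])$ for every $x$. This is the main theorem of Liu~\cite{Liu}, with his parameters set to $s=t=1$. The assertion about the heart is read off from the construction: $j_{x*}$ is exact for the Abramovich--Polishchuk heart, and its image lies in the torsion class at which Liu tilts.
\end{reminder}

\begin{reminder}\label{R1.5}
For a vector bundle $V$ on $E$, and $F\in\D(X\times E)$, put $F_V=p_*(F\otimes V^\vee)$. The functor $F\mapsto F_V$ is right adjoint to $(-)\bx V$ and left adjoint to $(-)\bx V[1]$. If $V$ has slope $\mu$, then $Z(F_V)=\rk(V)Z_\mu(F)$.

For each $\mu\in\QQ$ there is a Fourier--Mukai autoequivalence of $\D(E)$ taking the skyscraper sheaves to the stable bundles of slope $\mu$, see \cite[Chapter~14]{PoB}. Now let $A,B\in\D(X\times E)$. Then $\Hom(A,B)=0$ as soon as one of the following holds.
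\be
\item $\Hom(j_x^*A,j_x^*B[m])=0$ for all $x$ and all $m\leq0$.
\item For some $\mu\in\QQ$ we have $\Hom(A_V,B_V[m])=0$, for all stable $V$ of slope $\mu$ and all $m\leq0$.
\ee
Indeed, $\mathrm{RHom}(A,B)$ is the complex of global sections of a perfect complex on $E$, and (i) says that the fibres of the latter live in degrees $\geq1$. The autoequivalence turns (ii) into (i).
\end{reminder}

The next two lemmas are variants of the restriction and uniqueness results of \cite{LMPSZ}. We prove them in the form we need.

\begin{lemma}\label{L1.6}
A stability condition on $X\times E$ induces, for each $x$, a stability condition on $X$ for which $j_{x*}$ preserves phases and central charges.
\end{lemma}

\begin{proof}
By Reminder~\ref{R1.2}(ii) we must show that $\Hom(j_{x*}j_x^*F,G)=0$, for $F,G$ semistable with $\phi(F)>\phi(G)$. Choose a universal line bundle $\mathcal L$ on $E\times\mathrm{Pic}^0(E)$ whose direct image on $E$ is $\cO_x[-1]$. Let $u:X\times E\times\mathrm{Pic}^0(E)\la X\times E$ be the projection. Then $j_{x*}j_x^*F=u_*(u^*F\otimes\mathcal L)[1]$ and $u^!=u^*[1]$, so that
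\[
\Hom(j_{x*}j_x^*F,G)=\Hom(u^*F\otimes\mathcal L,\,u^*G).
\]
By Reminder~\ref{R1.2}(iii) all the fibres of $u^*F\otimes\mathcal L$ over $\mathrm{Pic}^0(E)$ are semistable of phase $\phi(F)$. Now apply Reminder~\ref{R1.5}(i).
\end{proof}

\begin{lemma}\label{L1.7}
A stability condition on $X$ has at most one $w$--extension.
\end{lemma}

\begin{proof}
The adjoints of $j_{x*}$ are $j_x^*$ and $j_x^*[-1]$. For any $w$--extension the functor $j_x^*$ therefore has amplitude in $[0,1]$. If $A$ is semistable for one extension, $B$ is semistable for another, and $\phi(A)>\phi(B)+1$, then Reminder~\ref{R1.5}(i) gives $\Hom(A,B)=0$. This holds for either order of the two extensions, hence Reminder~\ref{R1.2}(i) applies.
\end{proof}

\section{Elliptic versions of Theorems~\ref{T0.4} and~\ref{T0.8}}\label{S2}

The elliptic version of Theorem~\ref{T0.8} reads as follows.

\begin{theorem}\label{T2.1}
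Every $\s\in\Stab_\Lambda(X)$ has a $w$--extension $\s\bx w$, for every $w\in\hh$. It belongs to $\Stab_{\Lambda^2}(X\times E)$ and depends continuously on $(\s,w)$. Furthermore
\be
\item If a Fourier--Mukai functor $T:\D(X)\la\D(X')$ has amplitude in $[b,c]$ for $\s$ and $\s'$, then so does $T_E$ for $\s\bx w$ and $\s'\bx w$.
\item Tensoring with a line bundle of degree $m\geq0$ on $E$ has amplitude in $\big[0,\,m/(\pi\im w)\big]$.
\ee
\end{theorem}

Since there is no restriction on $\s$ we may iterate. For $\bw=(w_1,\dots,w_n)\in\hh^n$ put
\[
\s\bx\bw=\big(\cdots(\s\bx w_1)\bx\cdots\big)\bx w_n\ \in\ \Stab_{\Lambda\otimes\Lambda_n}(X\times E^n).
\]
When $X=\mathrm{Spec}(k)$, and $k$ has central charge $1$ and phase $0$, we denote the result by $\tau_\bw$. Skyscraper sheaves have phase $0$ for $\tau_\bw$, and for $\bw=(w,\dots,w)$ we recover the stability condition on $E^n$ of Example~\ref{E0.3}. The formulas of Notation~\ref{N1.3} show that $v(S\bx F)=v(S)\otimes v(F)$, and that $\s\bx\bw$ has central charge $Z_\s\otimes Z_{\tau_\bw}$.

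The elliptic version of Theorem~\ref{T0.4}(ii) is

\begin{theorem}\label{T2.2}
If $S\in\D(X)$ is $\s$--stable and $F\in\D(E^n)$ is $\tau_\bw$--stable, then $S\bx F$ is $(\s\bx\bw)$--stable.
\end{theorem}

In the rest of this section we collect some formal consequences.

\begin{lemma}\label{L2.3}
Assume Theorem~\ref{T2.1}. Then
\be
\item If $T$ has amplitude in $[b,c]$ for $\s$ and $\s'$, then so does $T_{E^n}$ for $\s\bx\bw$ and $\s'\bx\bw$.
\item For nonzero $S\in\D(X)$ and $F\in\D(E^n)$ we have $\phi^\pm(S\bx F)=\phi^\pm(S)+\phi^\pm(F)$.
\item Multiplication by $-1$ on any factor $E$ preserves $\s\bx\bw$. Permuting the factors has the effect of permuting the $w_j$.
\item Tensoring with a line bundle of degree $m\geq0$ on the $j^{\rm th}$ factor has amplitude in $[0,m/(\pi\im w_j)]$. Its inverse has amplitude in $[-m/(\pi\im w_j),0]$.
\ee
\end{lemma}

\begin{proof}
Part (i) is Theorem~\ref{T2.1}(i), used $n$ times. Applying it to the functor $k\mapsto S$ gives $\phi^+(S\bx F)\leq\phi^+(S)+\phi^+(F)$ and the opposite inequality for $\phi^-$. In particular (ii) holds for semistable objects. If $S_1\la S$ and $F_1\la F$ are the first HN factors, then $S_1\bx F_1\la S\bx F$ is nonzero by the K\"unneth formula, and this forces equality for $\phi^+$. The last HN factors do the same for $\phi^-$.

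By (i) it suffices to prove (iii) for the sign change on the last factor, and for the transposition of the last two. The sign change takes $w_n$--extensions to $w_n$--extensions, so Lemma~\ref{L1.7} applies. For the transposition we may assume $n=2$. Apply Theorem~\ref{T2.1}(i) to $T=j_{x*}$. We learn that pushforward from $X\times\{x\}\times E$ preserves phases, for $\s\bx w_2$ and $(\s\bx w_1)\bx w_2$. After the transposition the latter is therefore a $w_1$--extension of $\s\bx w_2$, and we use Lemma~\ref{L1.7} again.

Finally (iv) follows from Theorem~\ref{T2.1}(ii), part (i) and adjunction.
\end{proof}

\begin{observation}\label{O2.4}
Let $S$ be stable of phase $c$, and suppose we are in a situation where $I=S\bx(-)$ has amplitude in $[c,c]$. Then $I:\cP(\phi)\la\cP(\phi+c)$ is exact. It is fully faithful by the K\"unneth formula, because $\Hom(S,S)=k$ and there are no negative Exts between semistable objects of equal phase.

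Suppose that $I$ takes the stable factors of $F\in\cP(\phi)$ to stable objects. Then \emph{every subobject of $IF$ is $IF'$ for a subobject $F'\subset F$}. A stable subobject of $IF$ is isomorphic to the image of a stable factor of $F$, so for it the assertion follows from full faithfulness. For the general case divide by a stable subobject, and use induction on the length.
\end{observation}

\section{From $E^n$ to an arbitrary projective scheme}\label{S3}

In this section we assume Theorems~\ref{T2.1} and~\ref{T2.2}, and prove the results of the Introduction. The descent to $\pp^n$ and the restriction to $Y$, including the next lemma, follow Li~\cite{Li}. We only have to check that the factor $X$ does no harm. Let $\Gamma$ be the group of signed permutations, acting on $E^n$.

\begin{lemma}\label{L3.1}
The structure sheaf of $B_n=E^n\times_{\pp^n}E^n$ has a finite filtration, whose factors are line bundles on graphs $\{(x,gx)\}\cong E^n$ with $g\in\Gamma$. Each of them is an exterior product of line bundles of degree $\leq0$ on $E$.
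\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Write the points of $B_n$ as $(x,y)$. Let $C\subset E^n\times E$, with coordinates $(x,y_1)$, be the pullback of the universal divisor in $\mathrm{Sym}^n\pp^1\times\pp^1$. As a divisor
\[
C=\sum_{j=1}^n\big(\{y_1=x_j\}+\{y_1=-x_j\}\big).
\]
Removing the image of $y_1$ from the divisor $q(x)$ defines a morphism $C\la\pp^{n-1}$, and $B_n=C\times_{\pp^{n-1}}E^{n-1}$. In particular $B_n$ is flat over $C$.

Order the $2n$ components of $C$ as displayed. Then $\cO_C$ has a filtration with one factor for each component, namely the restriction to it of the ideal sheaf of the sum of its predecessors. A complete pair $\{y_1=x_l\}+\{y_1=-x_l\}$ of predecessors contributes the pullback of $\cO(-1,-1)$ from $\pp^1\times\pp^1$. On $\{y_1=-x_j\}$ the one remaining predecessor contributes $\cO(-E[2])$ in the variable $x_j$. All these line bundles are of the required kind.

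Pull this filtration back to $B_n$. The preimage of $\{y_1=\pm x_j\}$ is $E\times B_{n-1}$, the first coordinate being $x_j$, and induction completes the proof.
\end{proof}

\begin{proof}[Proof that Theorems~\ref{T0.4} and~\ref{T0.8} follow from Theorems~\ref{T2.1} and~\ref{T2.2}]
Put $\bw=(w,\dots,w)$, and keep the names $q,\iota$ for the products of these maps with $X$. By flat base change and Lemma~\ref{L3.1}, the object $q^*q_*F$ is an iterated extension of objects $g^*F\otimes N$, with $g\in\Gamma$ and with $N$ an exterior product of line bundles of degree $\leq0$. By Lemma~\ref{L2.3}(iii) and (iv) the functor $q^*q_*$ has amplitude in $[-\infty,0]$ for $\s\bx\bw$. Its left adjoint $q^*(q^*)^L$ therefore has amplitude in $[0,\infty]$, and Reminder~\ref{R1.2}(ii) gives a stability condition on $X\times\pp^n$ for which $q^*$ preserves phases.

The line bundle $q^*\cO(1)$ is an exterior product of line bundles of degree $2$. For $0\leq m\leq m_j$, Lemma~\ref{L2.3}(iv) shows that tensoring with $\cO(-m)[j]$ changes phases by at least
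\[
j-\frac{2nm_j}{\pi\im w}\ \geq\ 0 .
\]
The free resolution exhibits $\cO_Y$ as an iterated extension of $\cO$ and of such objects $\cO(-m)[j]$. Hence $\iota_*\iota^*$ has amplitude in $[0,\infty]$. A second use of Reminder~\ref{R1.2}(ii) gives a stability condition on $X\times Y$ for which $J=q^*\iota_*$ preserves phases. We define this to be $\s\bx\tau_w$.

The functor $J$ kills no nonzero object, so $\phi^\pm(JG)=\phi^\pm(G)$. We also have $J(S\bx F)=S\bx JF$ and $JT_Y=T_{E^n}J$. The assertions about classes and central charges follow, while Theorems~\ref{T0.8} and~\ref{T0.4}(i) follow from Lemma~\ref{L2.3}(i) and (ii).

We come to Theorem~\ref{T0.4}(ii). If $S\bx F$ is stable then $S$ and $F$ are semistable, and a proper nonzero subobject of either would give one of $S\bx F$. Conversely let $S$ and $F$ be stable, of phases $c$ and $\phi$. Write $I=S\bx(-)$, both over $Y$ and over $E^n$. Its right adjoint $I^R$ tensors with $S^\vee$ and pushes forward along $X$. It commutes with $J$ and has amplitude in $[-\infty,-c]$.

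Let $A\subset IF$ be a nonzero subobject in $\cP(\phi+c)$. Then $JA\subset IJF$. By Theorem~\ref{T2.2} and Observation~\ref{O2.4} we have $JA\cong IG$, with $G$ semistable of phase $\phi$. Thus $\Hom(G,JI^RA)\neq0$, and so $\phi^+(I^RA)=\phi$. There is therefore a stable $F'\in\D(Y)$ of phase $\phi$ and a nonzero map $IF'\la A$. By full faithfulness the composite $IF'\la A\subset IF$ comes from a nonzero map $F'\la F$, which must be an isomorphism. Hence $A=IF$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P0.11}]
An automorphism of $E\times E$ takes the diagonal to a fibre. By Lemma~\ref{L1.6} the stability condition $\s\bx(w,w')$ induces one on the diagonal $X\times E\subset X\times E\times E$. It has central charge $Z_{w+w'}$ and the functors $j_{x*}$ preserve phases, so it is $\s\bx(w+w')$.

Together with Lemma~\ref{L2.3}(i) and (iii) this shows, one factor at a time, that $\Delta_*:\D(E^n)\la\D(E^n\times E^n)$ preserves phases, where the parameter is $w+w'$ on the source and $w,w'$ on the two halves of the target. The adjoints of $\Delta_*$ are $\Delta^*$ and $\Delta^*[-n]$, hence $\Delta^*$ has amplitude in $[0,n]$. Now use Lemma~\ref{L2.3}(ii) and the formula $J(F\otimes\iota^*G)=\Delta^*(JF\bx q^*G)$.
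\end{proof}

\section{Extensions in the case of a rational central charge}\label{S4}

By definition a $w$--extension treats the objects $S\bx\cO_x$ correctly. Our first task is to show that it does the same for the objects $S\bx V$. For $\mu\in\RR$ put
\[
\nu_w(\mu)=\tfrac1\pi\arg(\mu-w)\in(-1,0).
\]

\begin{lemma}\label{L4.1}
Suppose that a $w$--extension of $\s$ is a stability condition, with respect to some lattice. Let $V$ be a stable bundle of slope $\mu$ on $E$, and put $\nu=\nu_w(\mu)$.
\be
\item The functor $F\mapsto F_V$ has amplitude in $[-\nu-1,-\nu]$.
\item Every semistable $F\in\D(X\times E)$ satisfies
\[
Q(F)\geq0\qquad\text{and}\qquad0\leq\im\frac{R(F)}{Z_w(F)}\leq\frac1{\im w}\ .
\]
\ee
\end{lemma}

\begin{proof}
An autoequivalence of $\D(E)$ takes a skyscraper sheaf to $V$. By Lemma~\ref{L1.6} there is a stability condition on $X$ for which $(-)\bx V$ preserves phases, and its central charge is $\rk(V)(\mu-w)Z$. Subtract $\nu$ from the phases and rescale, to obtain a stability condition $\s'$ with central charge $Z$.

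Let $S'$ be $\s'$--semistable of phase $\phi'$, and let $S$ be $\s$--semistable of phase $\phi$. A nonzero map $S'\la S$ gives a nonzero map $S'\bx V\la S\bx\cO_x$, whence $\phi'+\nu\leq\phi$. A nonzero map $S\la S'$ gives a nonzero map $S\bx\cO_x\la S'\bx V[1]$, whence $\phi\leq\phi'+\nu+1$. Thus the $\s$--phases of $S'$ lie in $[\phi'-1,\phi'+1]$, and $\s'=\s$ by Reminder~\ref{R1.2}(i). In other words $(-)\bx V$ has amplitude in $[\nu,\nu]$, and (i) follows by adjunction.

Now let $F$ be semistable of phase $\phi$. By (i) the number $Z(F_V)=\rk(V)Z_\mu(F)$ lies in the closed half plane of phases $[\phi-\nu-1,\phi-\nu]$. That is,
\[
\im\frac{(\mu-w)Z_\mu(F)}{Z_w(F)}\leq0 .
\]
This holds for all rational, hence for all real $\mu$. Put $\ell=R(F)/Z_w(F)$ and write $\mu-w=s-ia$ with $a=\im w$. As $Z_\mu(F)/Z_w(F)=1-(\mu-w)\ell$, the inequality says that
\[
(\im\ell)s^2-2a(\re\ell)s+a-a^2\im\ell\ \geq\ 0\qquad\text{for all }s\in\RR .
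\]
The discriminant is therefore $\leq0$, which means that $a|\ell|^2\leq\im\ell$. This gives $0\leq\im\ell\leq1/a$. Multiplying by $|Z_w(F)|^2$ turns it into $a|R(F)|^2\leq Q(F)+a|R(F)|^2$.
\end{proof}

\emph{For the rest of this section $\s$ and $\s'$ are rational.} The image $\overline\Lambda=Z(\Lambda)$ is then a discrete subgroup of $\CC$. The pairs $(R,D)$ lie in the lattice $\overline\Lambda^2$, and $Q$ takes its values in $\frac1N\ZZ$ for some integer $N>0$.

\begin{lemma}\label{L4.2}
The $w$--extension $\s\bx w$ exists for all $w\in\hh$. It is a stability condition with respect to $\overline\Lambda^2$, and depends continuously on $w$.
\end{lemma}

\begin{proof}
Restrict the stability condition of Reminder~\ref{R1.4} to a fibre, by Lemma~\ref{L1.6}. The result has central charge $Z$, and its heart contains, hence equals, the heart of $\s$. So Liu's stability condition is an $i$--extension, and $Q\geq0$ on its semistable objects by Lemma~\ref{L4.1}.

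By \eqref{eqQ} the form $Q$ is negative definite on the kernel of $Z_w$, for every $w\in\hh$. As $\hh$ is simply connected, Reminder~\ref{R1.1}(iii) deforms the $i$--extension to a continuous family with central charges $Z_w$. The restrictions to a given fibre all have central charge $Z$, and vary continuously for the distance $d$. By Reminder~\ref{R1.2}(i) they all equal $\s$.
\end{proof}

We write $w$--semistable for $(\s\bx w)$--semistable, and $\phi_w$ for the phase. The next two lemmas describe what happens at a wall, and what happens at the real axis.

\begin{lemma}\label{L4.3}
If $F$ is $w$--semistable, then one of the following holds.
\be
\item Every stable factor $F'$ of $F$ satisfies $Q(F')<Q(F)$.
\item For all $w'$ near $w$ the stable factors of $F$ remain stable, and have a common phase. In particular $F$ remains semistable.
\ee
\end{lemma}

\begin{proof}
Attach to each stable factor the vector $(|Z_w|,Z_{\overline w})\in\RR\times\CC$. The sum of these vectors is the one attached to $F$. By \eqref{eqQ} the form $Q$ is a positive multiple of the Lorentz form on $\RR\times\CC$, and by Lemma~\ref{L4.1} our vectors lie in the closed forward cone. Two vectors in this cone have inner product $\geq0$, and the inner product is $>0$ if they are not proportional. So (i) holds unless all the vectors are proportional. If they are, then the functions $w'\mapsto Z_{w'}(F')$ are positive multiples of each other, and the openness of stability gives (ii).
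\end{proof}

\begin{lemma}\label{L4.4}
Let $\mu\in\QQ$. Suppose that $Z_\mu(F)\neq0$, and that $F$ is $w$--semistable for all $w\in\hh$ near $\mu$. Then, for every stable bundle $V$ of slope $\mu$, the object $F_V$ is $\s$--semistable of phase $\phi_\mu(F)=\lim_{w\to\mu}\phi_w(F)$.
\end{lemma}

\begin{proof}
The limit exists and $F_V\neq0$, because $Z_\mu(F)\neq0$. Fix $\nu\in(-1,0)$, and let $w$ tend to $\mu$ along the ray on which $\nu_w(\mu)=\nu$. Lemma~\ref{L4.1}(i) puts the phases of $F_V$ in $[\phi_\mu(F)-\nu-1,\ \phi_\mu(F)-\nu]$. As $\nu$ varies, the only point common to these intervals is $\phi_\mu(F)$.
\end{proof}

We have arrived at the central argument of the article.

\begin{prop}\label{P4.5}
Theorem~\ref{T2.1}(i) holds for rational $\s$ and $\s'$.
\end{prop}

\begin{proof}
The right adjoint of $T$ is a Fourier--Mukai functor, whose base change is right adjoint to $T_E$. It therefore suffices to treat the upper bound. Suppose that $T$ has amplitude in $[-\infty,c]$, and that for some $w$ the functor $T_E$ does not. Taking a first HN factor, we find a triple $(w_0,A,F)$ in which $A\in\D(X'\times E)$ and $F\in\D(X\times E)$ are $w_0$--semistable, and
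\[
\Hom(A,T_EF)\neq0,\qquad\qquad\phi_{w_0}(A)>\phi_{w_0}(F)+c .
\]
Among all such triples choose one with $Q(A)+Q(F)$ minimal. This is possible because the values are nonnegative and discrete.

Since $Q\geq0$ on $A$ and on $F$, equation \eqref{eqQ} shows that the affine functions $Z_w(A)$ and $Z_w(F)$ have no zero in $\hh$. Extend the two phases from $w_0$ to all of $\hh$, as continuous branches of $\frac1\pi\arg Z_w$, and put
\[
f(w)=\phi_w(A)-\phi_w(F)-c .
\]
This is a bounded harmonic function on $\hh$. It extends continuously to every real point other than the zeros of $Z_w(A)Z_w(F)$, of which there are at most two. Let $\Omega$ be the connected component of $\{f>0\}$ which contains $w_0$.

We assert that $A$ and $F$ are $w$--semistable, with the phases just defined, for all $w\in\Omega$. The set where this holds is closed in $\Omega$ and contains $w_0$. Let $w$ belong to it. Some $w$--stable factor $A'$ of $A$ has $\Hom(A',T_EF)\neq0$, and some $w$--stable factor $F'$ of $F$ has $\Hom(A,T_EF')\neq0$. The triples $(w,A',F)$ and $(w,A,F')$ compete in our minimum, so Lemma~\ref{L4.3}(i) holds for neither $A$ nor $F$. Hence Lemma~\ref{L4.3}(ii) holds for both. The set is therefore open, which proves the assertion.

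On $\partial\Omega\cap\hh$ the function $f$ vanishes. The maximum principle for bounded harmonic functions allows finitely many exceptional boundary points. So there must be a real point of $\partial\Omega$ at which $Z_w(A)Z_w(F)\neq0$ and $f>0$. A small half disc around this point is connected, meets $\Omega$ and lies in $\{f>0\}$; it is therefore contained in $\Omega$. Choose a rational $\mu$ on its diameter, close to the centre.

Let $V$ be any stable bundle of slope $\mu$. By Lemma~\ref{L4.4} the objects $A_V$ and $F_V$ are semistable, and $\phi(A_V)-\phi(F_V)-c=f(\mu)>0$. The hypothesis on $T$ gives
\[
\phi^+\big((T_EF)_V\big)=\phi^+\big(T(F_V)\big)\leq\phi(F_V)+c<\phi(A_V),
\]
where $\phi^+(0)=-\infty$. Reminder~\ref{R1.5}(ii) now yields $\Hom(A,T_EF)=0$, a contradiction.
\end{proof}

When $X$ is itself a power of $E$, bounds like the following are a key step in \cite{Li}.

\begin{lemma}\label{L4.6}
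Theorem~\ref{T2.1}(ii) holds for rational $\s$.
\end{lemma}

\begin{proof}
Let $L$ have degree $m$. Then $Z_w(F\otimes L)=Z_{w-m}(F)$, and tensoring with $L$ fixes the objects $j_{x*}S$. By Lemma~\ref{L1.7} we have $\phi^\pm_w(F\otimes L)=\phi^\pm_{w-m}(F)$.

Let $t$ be a real variable. The phase $\phi_{w-t}$ of a stable object has derivative $\frac1\pi\im(R/Z_{w-t})$, which by Lemma~\ref{L4.1}(ii) lies in $[0,1/(\pi\im w)]$. At any given $t$ the object $F$ is an iterated extension of the stable factors of its HN factors, and these stay stable nearby. Hence the upper right Dini derivative of $\phi^+_{w-t}(F)$ is $\leq1/(\pi\im w)$, and the lower right Dini derivative of $\phi^-_{w-t}(F)$ is $\geq0$. Both functions are continuous, so we may integrate over $0\leq t\leq m$.
\end{proof}

\section{Extensions in the general case}\label{S5}

Applying Proposition~\ref{P4.5} to the identity functor gives
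\begin{equation}\label{eqLip}
d(\s\bx w,\s'\bx w)\leq d(\s,\s')
\end{equation}
for rational $\s,\s'\in\Stab_\Lambda(X)$. This estimate supplies both the support property and the passage to irrational central charges.

\begin{proof}[Proof of Theorem~\ref{T2.1}]
Fix $\s=(Z,\cP)\in\Stab_\Lambda(X)$ and $w\in\hh$. Choose a hermitian norm on $\Lambda_\CC$, and give $\Hom(\Lambda,\CC)$ the dual norm. Choose $\e>0$ so that the open ball of radius $2\e$ around $Z$ lifts to a neighbourhood $\{\s_W\}$ of $\s$, of diameter $<1/10$ for the distance $d$. For $F\in\D(X\times E)$ put
\[
u(F)=v(p_*F)-w\,v(j_0^*F)\in\Lambda_\CC .
\]
Then $W_w(F)=W(u(F))$ for every $W$. Since $\im w\neq0$, the map $u$ identifies $\Lambda_\RR^2$ with $\Lambda_\CC$.

Let $Z'$ be rational with $\|Z'-Z\|<\e$, and let $F$ be $(\s_{Z'}\bx w)$--semistable of phase $\phi$. If $W$ is rational and $\|W-Z'\|<\e$, then by \eqref{eqLip} the number $W(u(F))$ lies in the closed sector of phases $[\phi-\frac1{10},\phi+\frac1{10}]$. By density this sector contains the whole open disc of radius $\e\|u(F)\|$ around $Z'(u(F))$. The origin is not an interior point of the sector, and therefore
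\[
|Z'_w(F)|\ \geq\ \e\|u(F)\| .
\]
Thus $\s_{Z'}\bx w$ has the support property with respect to $\Lambda^2$, with a constant which does not depend on $Z'$.

Put $\delta=\e\sin(\pi/10)$, and choose $Z'$ with $\|Z'-Z\|<\delta$. Reminder~\ref{R1.1}(ii) gives a continuous family $\rho_W\in\Stab_{\Lambda^2}(X\times E)$, indexed by $\|W-Z'\|<\delta$, with central charges $W_w$ and at distance $\leq1/10$ from $\s_{Z'}\bx w$. For rational $W$ we have $\rho_W=\s_W\bx w$, by \eqref{eqLip} and Reminder~\ref{R1.2}(i). By continuity the functors $j_{x*}$ preserve phases for all $W$. In particular $\rho_Z$ is a $w$--extension of $\s$, and it is the limit of $\s_m\bx w$ for any sequence of rational $\s_m$ tending to $\s$.

The remaining assertions pass to the limit. If $T$ has amplitude in $[b,c]$ for $\s$ and $\s'$, then it has amplitude in $[b-2\eta,c+2\eta]$ for rational approximations at distance $\leq\eta$. So (i) follows from Proposition~\ref{P4.5}, and in the same way (ii) follows from Lemma~\ref{L4.6}. By (i) the estimate \eqref{eqLip} holds for all $\s,\s'$ and $w$. Together with the continuity in $w$ for rational $\s$, this gives the continuity in $(\s,w)$.
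\end{proof}

\section{Proof of Theorem~\ref{T2.2}}\label{S6}

Theorem~\ref{T2.1}, and with it Lemma~\ref{L2.3}, is now at our disposal. We use induction on $n$, there being nothing to prove for $n=0$. As before put $I=S\bx(-)$, write $I^R$ for its right adjoint, and let $c$ be the phase of $S$. We know that $IF$ is semistable. Suppose it is not stable, and let $A\subset IF$ be a stable subobject.

\medskip\noindent
\emph{Step 1: reduction to the rational case.}
Let $(\s,\bw)$ vary in a small connected neighbourhood, on which $S$, $F$ and $A$ remain stable. There $IF$ remains semistable, and $\Hom(A,IF)\neq0$ gives $\phi(A)\leq\phi(IF)$. The holomorphic function $\lambda=Z(A)/Z(IF)$ thus has imaginary part $\leq0$, and at the original point its value lies in $(0,1)$. By the open mapping theorem it is constant. Hence $A$ is a proper subobject of $IF$ throughout the neighbourhood.

We may therefore assume that $\s$ is rational and that $w_1,\dots,w_{n-1}\in\QQ+i\QQ$. Fix these data and $S$, and let only $w=w_n$ vary. The results of \S\ref{S4} then apply, to both $E^{n-1}\times E$ and $(X\times E^{n-1})\times E$. Among the counterexamples $(w,F)$ choose one with $Q(F)$ minimal. Choose $A$ as above, and complete to a triangle
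\[
A\la IF\la B\la A[1].
\]
By the previous paragraph $Z_w(A)=\lambda Z_w(IF)$ and $Z_w(B)=(1-\lambda)Z_w(IF)$, identically in $w$, with $0<\lambda<1$. Let $U\subset\hh$ be the connected component, through the chosen point, of the open set where $F$ is stable.

\medskip\noindent
\emph{Step 2: on the closure of $U$ in $\hh$, the objects $A$, $IF$ and $B$ are semistable of the same phase.}
The condition is closed and holds at one point of $U$, so it suffices to show that it is open in $U$. Suppose it holds at $w'\in U$, the common phase being $\phi$. For $w$ close to $w'$, the factors of the $w$--HN filtration of $A$ have all their $w'$--phases close to $\phi$. Their charges $Z_{w'}$ lie in a narrow sector and add up to $Z_{w'}(A)$, hence are bounded. By Reminder~\ref{R1.1}(iv) these factors belong to $\cP_{w'}(\phi)$.

The first of them is then a subobject of $A\subset IF$ in $\cP_{w'}(\phi)$, and so maps nontrivially to the $w$--semistable object $IF$. This gives $\phi_w^+(A)\leq\phi_w(IF)$. The $w$--phases of $A$ lie in a short interval and $Z_w(A)=\lambda Z_w(IF)$, so $A$ must be $w$--semistable of phase $\phi_w(IF)$. The same argument, with the last HN factor, applies to $B$.

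\medskip\noindent
\emph{Step 3: $U$ is all of $\hh$.}
Otherwise let $w'\in\hh$ be a boundary point of $U$. There $F$ is semistable but not stable. Since it is stable at points arbitrarily close to $w'$, Lemma~\ref{L4.3}(ii) fails. So the $w'$--stable factors of $F$ have smaller $Q$, and by minimality $I$ takes them to stable objects. By Step~2 and Observation~\ref{O2.4} the map $A\la IF$ is the image under $I$ of a nonzero map $F'\la F$.

Now return to a point of $U$. There $IF'\cong A$ is semistable of the same phase as $IF$. Hence $F'$ is semistable of the same phase as the stable object $F$, and $F'\la F$ is an epimorphism. This is impossible, as $Z(F')=\lambda Z(F)$ with $\lambda<1$.

\medskip\noindent
\emph{Step 4: the contradiction.}
Choose $\mu\in\QQ$ with $Z_\mu(F)\neq0$, and a stable bundle $V$ of slope $\mu$. The functor $(-)_V$ commutes with $I$ and $I^R$. By Steps~2 and~3 and Lemma~\ref{L4.4}, the triangle
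\[
A_V\la I(F_V)\la B_V\la A_V[1]
\]
is a short exact sequence of nonzero semistable objects, of phase $\phi_\mu(F)+c$. By the induction on $n$ and Observation~\ref{O2.4}, its first map is the image under $I$ of a nonzero subobject $F'\subset F_V$. By adjunction the composite $F'\la F_V\la I^RB_V$ vanishes.

Let $C$ be the cone on the map $F\la I^RB$ adjoint to $IF\la B$. This map is nonzero. For every $w\in\hh$ the object $F$ is stable and $\phi^+_w(I^RB)\leq\phi_w(F)$, so $F$ injects into the first HN factor of $I^RB$. It follows that $\phi^+_w(C)\leq\phi_w(F)$, and Lemma~\ref{L4.1}(i) gives
\[
\phi^+(C_V)\leq\phi_w(F)-\nu_w(\mu).
\]
Let $w$ tend to $\mu$ in such a way that $\nu_w(\mu)$ tends to $0$. We obtain $\phi^+(C_V)\leq\phi_\mu(F)=\phi(F')$, and so $\Hom(F',C_V[-1])=0$. But the inclusion $F'\la F_V$ is nonzero and dies in $I^RB_V$, hence factors through $C_V[-1]$. This contradiction proves Theorem~\ref{T2.2}.\hfill$\Box$

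\begin{thebibliography}{99}

\bibitem{Ba} A.~Bayer, \emph{A short proof of the deformation property of Bridgeland stability conditions}, Math. Ann. \textbf{375} (2019).

\bibitem{BMS} A.~Bayer, E.~Macr\`i and P.~Stellari, \emph{The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. \textbf{206} (2016).

\bibitem{Br} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. (2) \textbf{166} (2007).

\bibitem{Ch} Y.~Cheng, \emph{A remark on the full support property}, arXiv:2608.14540.

\bibitem{Fan} Y.-W.~Fan, \emph{Special Lagrangians and Bridgeland stable objects beyond geometric stability conditions: the product case}, arXiv:2602.03041.

\bibitem{GRRZ} F.~Giovenzana, A.-A.~Robotis, F.~Rota and V.~Zuliani, \emph{Stability conditions supported on Lefschetz classes}, arXiv:2608.16013.

\bibitem{HKS} F.~Haiden, L.~Katzarkov and C.~Simpson, \emph{Spectral networks and stability conditions for Fukaya categories with coefficients}, arXiv:2112.13623.

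\bibitem{Li} C.~Li, \emph{A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.

\bibitem{LLL} C.~Li, Zhiyu Liu, Ziqi Liu, E.~Macr\`i, A.~Perry, P.~Stellari and X.~Zhao, \emph{Stability conditions and moduli spaces on projective families}, arXiv:2607.28411.

\bibitem{LMPSZ} C.~Li, E.~Macr\`i, A.~Perry, P.~Stellari and X.~Zhao, \emph{Stability conditions on products of curves and Hilbert schemes of surfaces}, arXiv:2512.14207.

\bibitem{Liu} Y.~Liu, \emph{Stability conditions on product varieties}, J. Reine Angew. Math. \textbf{770} (2021); arXiv:1907.09326.

\bibitem{PoB} A.~Polishchuk, \emph{Abelian varieties, theta functions and the Fourier transform}, Cambridge Tracts in Mathematics, vol.~153, Cambridge University Press, 2003.

\bibitem{Po} A.~Polishchuk, \emph{Constant families of $t$-structures on derived categories of coherent sheaves}, Mosc. Math. J. \textbf{7} (2007); arXiv:math/0606013.

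\end{thebibliography}

\end{document}
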